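\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{AlgBasic}{The Basic Algorithm}
\newtheorem*{AlgMain}{The Main Algorithm}

\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The number and typical structure of finite lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there are $2^{(n/2)^{3/2}+O(n^{3/2-c})}$ lattices with $n$
elements, where $c>0$ is an absolute constant. The 1971 lower bound of Klotz
and Lucht therefore has the correct exponent, and this closes the gap left by
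Kleitman and Winston in 1980. We also describe a typical lattice: up to a
negligible number of edges, its Hasse diagram consists of half of the
incidences of an approximate projective plane. The proof combines a container
algorithm with a lemma which says that the Hasse diagram of every lattice is
nearly bipartite. As a by-product, we show that almost every $C_4$-free graph
has $(1/4+o(1))n^{3/2}$ edges.
\end{abstract}

\maketitle

\section{Introduction}

Many families of discrete structures are hardly larger than the collection of
substructures of their densest members. Two classical examples are
triangle-free graphs, almost all of which are bipartite by a theorem of
Erd\H{o}s, Kleitman and Rothschild~\cite{EKR}, and partial orders, almost all
of which have three levels by a theorem of Kleitman and Rothschild~\cite{KR}.
Such statements are more delicate when the extremal objects are sparse, and
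they can fail: Morris and Saxton~\cite{MS} found $\eps>0$ such that there are
at least $2^{(1+\eps)\ex(n,C_6)}$ $C_6$-free graphs for infinitely many $n$.
In this paper we settle the question for finite lattices, one of the two
families for which Kleitman and Winston~\cite{KW80,KW82} devised the encoding
argument that later grew into the container method.

A \emph{lattice} is a partially ordered set in which any two elements $x,y$
have a least upper bound $x\vee y$ and a greatest lower bound. Let $\ell(n)$
be the number of lattices on the set $\{1,\dots,n\}$, and write
$m=(n/2)^{3/2}$ throughout. In 1971, Klotz and Lucht~\cite{KL} proved that
$\ell(n)\ge 2^{(1+o(1))m}$; such lattices arise from a projective plane by
keeping an arbitrary set of its incidences. In 1980, Kleitman and
Winston~\cite{KW80} proved an upper bound of the form $2^{O(n^{3/2})}$.
Together, these results give
\[
1.27^{\,n^{3/2}} \le \ell(n) \le 6.12^{\,n^{3/2}}
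\]
for large $n$ (see also~\cite{HR}), and to our knowledge the gap has not been
narrowed since. Our main theorem shows that the lower bound is the truth.
Here and below, $c=10^{-5}$, and $\log$ is the logarithm to base~$2$.

\begin{thm}\label{thm:count}
The number of lattices with $n$ elements satisfies
\[
\log \ell(n) = (n/2)^{3/2}+O\big(n^{3/2-c}\big).
\]
\end{thm}

Since $\log n!=O(n\log n)$, the same formula counts lattices up to
isomorphism. We have not tried to optimise $c$. The lower bound wins only
narrowly. Following~\cite{MS}, take a plane with about $n/4$ points, double
every point and every line, and replace each incidence by one of the seven
matchings in $K_{2,2}$. This produces $7^{(1+o(1))(n/4)^{3/2}}$ lattices, and
the resulting constant $(\log 7)/8=0.3509\ldots$ is within one per cent of
$2^{-3/2}=0.3535\ldots$.

Our second theorem says that almost every lattice\footnote{That is, a
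proportion tending to $1$ as $n\to\infty$. The proof applies both to labelled
lattices and to isomorphism classes.} resembles those of Klotz and Lucht. We
write $x\lessdot y$, and call $(x,y)$ a \emph{covering pair}, if $x<y$ and no
element lies strictly between them.

\begin{defn}
A bipartite graph with $n$ vertices and parts $P,Q$ is a
\emph{$\delta$-plane} if $|P|,|Q|\ge(1/2-\delta)n$, it has $(1\pm\delta)m$
edges, and all but $\delta n^2$ of the pairs of vertices that lie in the same
part have exactly one common neighbour.
\end{defn}

\begin{thm}\label{thm:typical}
For every $\delta>0$, almost every lattice with $n$ elements has
$(1/2\pm\delta)m$ covering pairs. Moreover, there is a $\delta$-plane on its
elements, with parts $P$ and $Q$, such that all but $\delta m$ of the covering
pairs are edges of this graph with their lower element in $P$.
\end{thm}

We shall deduce both theorems from a result on $C_4$-free graphs. Kleitman and
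Winston~\cite{KW82} showed that there are $2^{O(n^{3/2})}$ such graphs on $n$
vertices, and Balogh and Samotij~\cite{BS} showed that almost all of them have
at most $(1-\eps)\ex(n,C_4)$ edges, for some fixed $\eps>0$. Very recently,
Yang~\cite{Y1} proved that their number is $2^{(1/2+o(1))n^{3/2}}$, and then
extended the method to $K_{s,t}$-free graphs and Sidon sets~\cite{Y2}. Our
argument gives the following refinement of Yang's theorem.

\begin{thm}\label{thm:C4}
There are $2^{n^{3/2}/2+O(n^{3/2-c})}$ $C_4$-free graphs on $\{1,\dots,n\}$,
and almost all of them have $n^{3/2}/4+O(n^{3/2-c})$ edges.
\end{thm}

Our starting point is the method which Alon, Balogh, Morris and
Samotij~\cite{ABMS} used to count sum-free sets. One selects a few elements of
an independent set in a hypergraph, runs the Kleitman--Winston algorithm on
the link graph of these elements, and observes that the selected elements
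determine everything that the algorithm does. We apply this to the hypergraph
of four-cycles, taking links repeatedly, as in the general container theorems
of~\cite{BMS,ST}. To obtain sharp constants we borrow three ideas from
Yang~\cite{Y1}. We set aside the four-cycles that have a diagonal of large
codegree, we split vertices so as to turn the count into one of matchings, and
we control the split by a weighted Cauchy--Schwarz inequality.

There are three new ingredients. The one which brings lattices within reach is
Proposition~\ref{prop:lattice}: all but $O(n^{4/3})$ edges of the Hasse
diagram of any lattice go upwards from one part of a bipartition to the other.
The second is a decomposition into clusters with separated cores
(Lemma~\ref{lem:clusters}), which is responsible for the power saving. The
third is a strict form of Yang's inequality for matchings
(Lemma~\ref{lem:match}), which yields the typical structure.

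Section~\ref{sec:struct} contains the statement of our result on $C_4$-free
graphs and the deduction of Theorem~\ref{thm:C4}. We build containers in
Sections~\ref{sec:basic} and~\ref{sec:alg}, and count inside them in
Section~\ref{sec:match}. Theorems~\ref{thm:count} and~\ref{thm:typical} are
proved in Section~\ref{sec:lattice}.

\section{A structural theorem for $C_4$-free graphs}\label{sec:struct}

We identify graphs with their edge sets, so that $|G|$ is the number of edges
of $G$. Given a graph $H$, let $\F(H)$ be the family of its $C_4$-free
subgraphs, and put
\[
\Phi(H)=\frac12\sum_{v\in V(H)}\sqrt{d_H(v)}.
\]
Thus $\Phi(K_n)=n\sqrt{n-1}/2$ and $\Phi(K_{a,b})=(a\sqrt b+b\sqrt a)/2$.

\begin{thm}\label{thm:struct}
Let $n$ be sufficiently large, let $H$ be a complete or complete bipartite
graph with $n$ vertices, and write $\Phi=\Phi(H)$.
\begin{enumerate}
\item[$(a)$] We have $\log|\F(H)|\le\Phi+n^{3/2-c}$.
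\item[$(b)$] For all but at most $2^{\Phi-n^{7/5}}$ graphs $G\in\F(H)$, there
is a graph $\Pi\subseteq H$ with at most $n^{2-c}$ four-cycles such that each
of
\[
\big||\Pi|-\Phi\big|,\qquad |G\setminus\Pi|,\qquad \big||G|-\Phi/2\big|
\]
is at most $n^{3/2-c}$.
\end{enumerate}
\end{thm}

For lower bounds we use the theorem of Ingham~\cite{In}, which implies that
$[x-x^{2/3},x]$ contains a prime when $x$ is large. Hence, for every large
$N$, there is a prime $q$ with
\begin{equation}\label{eq:prime}
q^2+q+1\le N\qquad\text{and}\qquad q^3\ge N^{3/2}-O(N^{4/3}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:C4}]
For each prime $q$, the polarity graph~\cite{Br,ERS} is $C_4$-free and has
$q^2+q+1$ vertices and $q(q+1)^2/2$ edges. Taking its subgraphs and
using~\eqref{eq:prime}, we get $\log|\F(K_n)|\ge\Phi(K_n)-O(n^{4/3})$. As
$7/5>4/3$, both assertions follow from Theorem~\ref{thm:struct}.
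\end{proof}

In Sections~\ref{sec:basic}--\ref{sec:match} we fix $H$ as in
Theorem~\ref{thm:struct}, assume that $n$ is large, and set
\[
L=n^{1/20000}\qquad\text{and}\qquad\sigma=n^{3/2}/L.
\]
All implicit constants are absolute. We shall often use the fact that, for
$s\ge1$, at most $2^{O(s\log n)}$ subgraphs of $H$ have at most $s$ edges.

\section{Containers of small maximum degree}\label{sec:basic}

We begin with a simple algorithm which confines a $C_4$-free graph to a
container whose degrees are not much larger than $\sqrt n$.

Our algorithms take a graph $G\in\F(H)$ as input, and maintain disjoint sets
$S$ of \emph{selected} and $A$ of \emph{available} edges, with
$S\subseteq G\subseteq S\cup A$. Initially $S=\emptyset$ and $A=H$. To
\emph{test} an edge of $A$ is to remove it from $A$ and, if it belongs to $G$,
to add it to $S$. To \emph{discard} an edge is to remove it from $A$ without a
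test. Tests are the only access that an algorithm has to $G$, and all choices
are made according to fixed orderings. The following principle is the basis of
the counting, as it is in~\cite{ABMS}.

\begin{obs}\label{obs:replay}
The whole run of such an algorithm is determined by the final set $S$.
\end{obs}

\begin{proof}
A tested edge belongs to $G$ if and only if it belongs to the final set $S$.
We can therefore repeat the run, using $S$ to answer the tests.
\end{proof}

\begin{AlgBasic}
Let $k=\lceil\sqrt n/L\rceil$.
\begin{enumerate}
\item[$(a)$] For each vertex in turn, test available edges at this vertex
until it meets at least $k$ selected edges or no available ones. Let $S_0$ be
the set selected in this step. The \emph{link graph} $\Gamma$ joins two
vertices if they have a common neighbour in $S_0$.
\item[$(b)$] For each vertex $u$ in turn, repeat the following while
$|N_A(u)|>2L\sqrt n$. Take a vertex $v$ of maximum degree in $\Gamma[N_A(u)]$,
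and test $uv$. If it is selected, then discard every available edge $uv'$ with
$vv'\in\Gamma$.
\end{enumerate}
\end{AlgBasic}

\begin{lemma}\label{lem:basic}
The Basic Algorithm discards no edge of $G$. When it stops, $|S|=O(\sigma)$
and $\Delta(A)\le2L\sqrt n$.
\end{lemma}

\begin{proof}
Suppose that $uv,uv'\in G\setminus S_0$, and that $v$ and $v'$ have a common
neighbour $x$ in $S_0$. Then $x\ne u$, so $uvxv'$ is a four-cycle in $G$,
which is impossible. This proves the first assertion. The bound on $\Delta(A)$
is the stopping condition.

Step $(a)$ selects at most $kn=O(\sigma)$ edges. After it, every endpoint of
an available edge has degree at least $k$ in $S_0$. Consider a set $U=N_A(u)$
in step $(b)$, and let $d(x)$ be the number of neighbours that $x$ has in $U$
in the graph $S_0$. Then $s=\sum_xd(x)\ge k|U|\ge2n$. Since $S_0$ is
$C_4$-free,
\[
2\,|\Gamma[U]|=\sum_xd(x)\big(d(x)-1\big)\ge\frac{s^2}{n}-s
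\ge\frac{s^2}{2n}\ge\frac{|U|^2}{2L^2}.
\]
So each selection at $u$ multiplies $|N_A(u)|$ by at most $1-1/(2L^2)$, and
there are $O(L^2\log n)$ such selections. In total, step $(b)$ selects
$O(nL^2\log n)=O(\sigma)$ edges.
\end{proof}

\section{The algorithm argument}\label{sec:alg}

We cannot expect to make the containers nearly $C_4$-free. In the doubled
plane from the introduction, for instance, the natural container has many
four-cycles through the two copies of each point. We shall show that pairs of
this kind account for nearly all of the four-cycles that survive. Given a
graph $D$ on $V(H)$, call a four-cycle $xyx'y'$ \emph{generic} if neither of
its diagonals $xx'$, $yy'$ belongs to $D$.

\begin{prop}\label{prop:cont}
For every $G\in\F(H)$ there are a set $S\subseteq G$ with $|S|=O(\sigma)$, and
graphs $A\subseteq H$ and $D$ on $V(H)$ which depend only on $S$, such that
\begin{enumerate}
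\item[$(i)$] $G\setminus S\subseteq A$ and $\Delta(A)\le2L\sqrt n$;
\item[$(ii)$] $\Delta(D)\le L^{12}$;
\item[$(iii)$] $A$ contains at most $n^2/L^2$ generic four-cycles.
\end{enumerate}
\end{prop}

\subsection{Description of the algorithm}

Put $T=\sqrt n/L^9$ and $r=\lceil L^{12}\rceil$, and call two vertices
\emph{partners} if they have at least $T$ common neighbours in the current
graph $A$. For a multiset $\HH$ of sets of edges, let $\HH[A]$ consist of the
members that are contained in $A$. The \emph{degree} of an edge $e$ in
$\HH[A]$ is the number of these that contain $e$. We use the thresholds
\[
\tau_1=1,\qquad\tau_2=L^2T,\qquad\tau_3=L^4T,\qquad\tau_4=L^6T.
\]
Step 2 below is the deletion procedure of~\cite{Y1}.

\begin{AlgMain}\leavevmode

\smallskip\noindent\textbf{Step 1.} Run the Basic Algorithm.

\smallskip\noindent\textbf{Step 2.} While some vertex $x$ has at least $r$
partners, take a set $Y$ of $r$ of them, and test every available edge between
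$Y$ and $N_A(x)$. When this process ends, let $D$ be the graph of partners.
From now on $D$ is fixed.

\smallskip\noindent\textbf{Step 3.} Let $\HH_4$ consist of the edge sets of
the generic four-cycles in $A$, and let $\HH_3$, $\HH_2$ and $\HH_1$ be empty
multisets. Repeat the following for as long as possible.
\begin{enumerate}
\item[$(a)$] Find the least $j$ such that some $e\in A$ has degree at least
$\tau_j$ in $\HH_j[A]$. Let $h_1,\dots,h_t$ be the members of $\HH_j[A]$ that
contain $e$.
\item[$(b)$] Test $e$. If it is selected, add
$h_1\setminus\{e\},\dots,h_t\setminus\{e\}$ to $\HH_{j-1}$.
\end{enumerate}
\end{AlgMain}

Thus $\HH_3$, $\HH_2$ and $\HH_1$ record successive links of selected edges.
Each member of $\HH_j$ is obtained from a member of $\HH_4$ by deleting $4-j$
edges of $G$. In particular, no edge is selected when $j=1$, so the algorithm
is well defined. It terminates because every iteration makes $A$ smaller.

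\subsection{Proof of Proposition~\ref{prop:cont}}

After Step 1 we have $|A|\le Ln^{3/2}$. We bound the number of edges selected
in each of the other two steps.

\begin{claim}\label{cl:two}
Step 2 selects at most $6\sigma$ edges.
\end{claim}

\begin{proof}
Each round tests at least $rT/2\ge L^3\sqrt n/2$ edges, so there are at most
$2n/L^2$ rounds. In a given round, let $d(z)$ be the number of neighbours that
$z\in N_A(x)$ has in $Y$ in the graph $G$. Two vertices of $Y$ have at most
one common neighbour in $G$, so the round selects at most
\[
\sum_zd(z)\le\sum_z\bigg(1+\binom{d(z)}2\bigg)\le2L\sqrt n+\binom r2
\le3L\sqrt n
\]
edges.
\end{proof}

\begin{claim}\label{cl:pairs}
For each $j$, two distinct edges lie together in at most $T$ members of
$\HH_j$.
\end{claim}

\begin{proof}
A member of $\HH_j$ gives rise to a member of $\HH_{j-1}$ only when one of its
edges leaves $A$, and it is then no longer in $\HH_j[A]$. Distinct members of
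$\HH_j$ therefore come from distinct members of $\HH_4$, and it suffices to
consider $j=4$. Two disjoint edges lie in at most two four-cycles. A
four-cycle through $ux$ and $uy$ has $xy$ as a diagonal. If the cycle is
generic, then $x$ and $y$ were not partners at the end of Step 2, so there are
fewer than $T$ choices for its last vertex.
\end{proof}

\begin{claim}\label{cl:three}
Step 3 selects at most $6\sigma$ edges.
\end{claim}

\begin{proof}
Fix $j\in\{2,3,4\}$. By the minimality of $j$, members are added to
$\HH_{j-1}$ only when all degrees in $\HH_{j-1}[A]$ are below $\tau_{j-1}$. By
Claim~\ref{cl:pairs}, one selection raises each of these degrees by at most
$T$. They are therefore at most $\tau_{j-1}+T\le2\tau_j/L^2$ at all times.

Every member of $\HH_{j-1}$ is contained in $A$ when it is added. Charge it to
the first of its edges to leave $A$, or to any of its edges if none ever does.
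Each edge is charged at most $2\tau_j/L^2$ times, so at most
$Ln^{3/2}\cdot2\tau_j/L^2=2\sigma\tau_j$ members are ever added. A selection
with this value of $j$ adds at least $\tau_j$ members, so there are at most
$2\sigma$ such selections.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cont}]
Let $S$, $A$ and $D$ be the output of the Main Algorithm. By
Observation~\ref{obs:replay}, $S$ determines $A$ and $D$. By
Lemma~\ref{lem:basic} and Claims~\ref{cl:two} and~\ref{cl:three}, we have
$|S|=O(\sigma)$, and $(i)$ holds. Step 2 ensures that $\Delta(D)\le r-1$,
which gives $(ii)$. Finally, each edge of $A$ lies in fewer than $\tau_4$
generic four-cycles of $A$, and $Ln^{3/2}\tau_4=n^2/L^2$.
\end{proof}

\section{The matching argument}\label{sec:match}

In this section we count the graphs $G$ that correspond to a given set $S$.
Apart from a few edges, each of them will be a matching in an auxiliary graph,
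which is obtained from $A$ by splitting its vertices.

\subsection{An inequality for matchings}

Let $M(F)$ be the number of matchings in a graph $F$, including the empty one.
Yang~\cite{Y1} proved that $\log M(F)\le\Phi(F)$. We need a gain at every
vertex of degree at least two. We use the same induction as Yang, with smaller
weights. Define
\[
\omega(0)=1\qquad\text{and}\qquad
\omega(d)=2+0.66\,(d-1)\quad\text{for }d\ge1.
\]

\begin{lemma}\label{lem:match}
Every graph $F$ satisfies $M(F)\le W(F)$, where
$W(F)=\prod_v\omega(d_F(v))^{1/2}$.
\end{lemma}

\begin{proof}
We use induction on $|F|$. Both sides are multiplicative over components, so
we may assume that $F$ is connected and has maximum degree $d\ge1$.

Suppose first that $d\le2$, and let $\varphi=(1+\sqrt5)/2$. A path with
$k\ge2$ vertices has at most $2\varphi^{k-2}$ matchings, by the Fibonacci
recurrence. A cycle of length $k\ge3$ has
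$\varphi^k+(-\varphi)^{-k}\le7^{k/4}$ matchings. These bounds suffice, since
$\varphi^2<\sqrt7<\omega(2)$.

Now let $d\ge3$. Take a vertex $u$ of degree $d$, and a neighbour $v$ of $u$
whose degree $s$ is as large as possible. If $s=1$, then $F$ is a star and
$M(F)^2=(d+1)^2\le2^{d+1}\le W(F)^2$. So assume that $s\ge2$, and set
\[
\rho(j)=\big(\omega(j-1)/\omega(j)\big)^{1/2}.
\]
Then $\rho(1)^2=1/2$, and $\rho(j)^2=1-0.66/\omega(j)$ for $j\ge2$, so $\rho$
is increasing. When a vertex of degree at most $j$ loses an edge, its factor
in $W$ is therefore multiplied by at most $\rho(j)$. Since
$M(F)=M(F-uv)+M(F-u-v)$, the induction hypothesis gives
\begin{equation}\label{eq:rec}
\frac{M(F)}{W(F)}\le\rho(d)\rho(s)+\frac{\theta}{\sqrt{\omega(d)\omega(s)}},
\qquad\text{where }\theta=\rho(s)^{d-1}\rho(d)^{s-1}.
\end{equation}
By two applications of the inequality of arithmetic and geometric means,
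\[
\rho(d)\rho(s)\le1-\frac{0.33}{\omega(d)}-\frac{0.33}{\omega(s)}
\le1-\frac{0.66}{\sqrt{\omega(d)\omega(s)}}.
\]
We are thus done whenever~\eqref{eq:rec} holds with $\theta\le0.66$. If $s=2$,
let $z$ be the neighbour of $v$ other than $u$.

\medskip\noindent\textbf{Case 1:} $s\ge3$. For $j\ge2$ we have
$\rho(j)^{-2}=1+1/(j-1+\beta)$, where $\beta=2/0.66-1>0$. The function
$(1+1/(x+\beta))^x$ is increasing for $x>0$, so $\rho(j)^{j-1}$ is decreasing
in $j$. As $\rho(s)\le\rho(d)$, it follows that
\[
\theta\le\rho(s)^{s-1}\rho(d)^{d-1}\le\rho(3)^4=(2.66/3.32)^2<0.66.
\]

\medskip\noindent\textbf{Case 2:} $s=2$, and either $d\ge4$ or $d_F(z)\le2$.
At least three edges join $\{u,v\}$ to other vertices of degree at most two.
We may therefore replace $\theta$ in~\eqref{eq:rec} by
$\rho(2)^3=(2/2.66)^{3/2}<0.66$.

\medskip\noindent\textbf{Case 3:} $s=2$ and $d=d_F(z)=3$. Deleting a vertex of
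degree two from a graph of maximum degree at most three multiplies $W$ by at
most $\rho(3)^2/\sqrt{\omega(2)}=\sqrt{2.66}/3.32<1/2$. Since $u$ and $z$ have
degree two in $F-v$, the induction hypothesis gives
\[
M(F)=M(F-v)+M(F-v-u)+M(F-v-z)\le\Big(\frac12+\frac14+\frac14\Big)W(F).
\qedhere
\]
\end{proof}

\subsection{Clusters and cores}

The next lemma uses the familiar device of removing balls from a graph one at
a time. The point is to centre each ball at a vertex of maximum degree.

\begin{lemma}\label{lem:clusters}
There is an absolute constant $\eps>0$ such that the vertex set of any graph
can be partitioned into \emph{clusters} $X$, with non-empty \emph{cores}
$X^\circ\subseteq X$, so that
\begin{enumerate}
\item[$(i)$] any two vertices of a cluster are at distance at most $512$;
\item[$(ii)$] no edge joins the cores of two distinct clusters;
\item[$(iii)$] if $|X|\ge2$, then
$\log\omega(|X|)\le(1-2\eps)\sqrt{|X^\circ|}$.
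\end{enumerate}
\end{lemma}

\begin{proof}
Take a vertex of maximum degree $\Delta$, and let $X^\circ$ and $X$ be the
balls around it of radius $255$ and $256$ respectively. Delete $X$, and repeat
in the graph that remains. Property $(i)$ is clear. Property $(ii)$ holds
because all remaining neighbours of $X^\circ$ are deleted with $X$.

For $(iii)$, let $k=|X^\circ|$. Suppose first that $X=X^\circ$, so that
$k\ge2$. We claim that $\omega(k)<2^{\sqrt k}$. For $k=2,3,4$ this says that
$2.66<2.665\ldots$, $3.32<3.321\ldots$ and $3.98<4$. For larger $k$ it follows
because $2^{\sqrt x}$ has derivative at least $\ln2>0.66$ when $x\ge4$.

If $X\ne X^\circ$, then $k\ge256$. Moreover $k\ge\Delta+1$, so
$|X|\le(\Delta+1)k\le k^2$, and hence
$\omega(|X|)\le\omega(k^2)<k^2\le2^{\sqrt k}$. In both cases the inequality is
strict. Since $\log\omega(k^2)=o(\sqrt k)$ as $k\to\infty$, a suitable $\eps$
exists.
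\end{proof}

\subsection{Proof of Theorem~\ref{thm:struct}}

Fix a set $S$ which arises in Proposition~\ref{prop:cont}, with its graphs $A$
and $D$. For each vertex $u$, let $\X_u$ be the partition of $N_A(u)$ given by
Lemma~\ref{lem:clusters} for the graph $D[N_A(u)]$.

Let $F$ be the graph whose vertices are the pairs $(u,X)$ with $X\in\X_u$, and
in which each $uv\in A$ is represented by an edge between $(u,X)$ and $(v,Y)$,
where $v\in X$ and $u\in Y$. We identify the edges of $F$ with those of $A$.
Note that $(u,X)$ has degree $|X|$ in $F$. Let $\Pi\subseteq A$ be the set of
edges whose two ends both have degree one in $F$, and put
\[
\Psi=\sum_u\ \sum_{X\in\X_u,\ |X|\ge2}\sqrt{|X^\circ|}.
\]
All of these objects are determined by $S$. The first claim is the weighted
Cauchy--Schwarz argument of~\cite{Y1}, applied to the cores.

\begin{claim}\label{cl:CS}
We have $\sum_u\sum_{X\in\X_u}\sqrt{|X^\circ|}\le2\Phi+6\sigma$.
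\end{claim}

\begin{proof}
For each vertex $u$, let
$f_u=\sum_{X\in\X_u}|X^\circ|^{-1/2}\mathbf 1_{X^\circ}$. This vector has
entries in $[0,1]$ and is supported on $N_A(u)$. We must bound the sum of all
entries of all of the vectors $f_u$.

Suppose that $u\ne u'$ and $uu'\notin D$, and let $g(u,u')$ be the number of
generic four-cycles in $A$ with diagonal $uu'$. We claim that
\begin{equation}\label{eq:inner}
\langle f_u,f_{u'}\rangle\le1+g(u,u').
\end{equation}
We may assume that some vertex $v$ lies in both supports, say in a core $C$ at
$u$ and a core $C'$ at $u'$. The vertices of $C\cap C'$ contribute
$|C\cap C'|/\sqrt{|C||C'|}\le1$ to the inner product. Any other vertex $v'$ in
both supports contributes at most $1$. It lies in a different core from $v$ at
either $u$ or $u'$, so $vv'\notin D$ by Lemma~\ref{lem:clusters}$(ii)$, and
the cycle $uvu'v'$ is generic. This proves~\eqref{eq:inner}.

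There are at most $n(L^{12}+1)$ other ordered pairs $(u,u')$, and each has
$\langle f_u,f_{u'}\rangle\le2L\sqrt n$. By
Proposition~\ref{prop:cont}$(iii)$, every set $P$ of vertices therefore
satisfies
\[
\Big\|\sum_{u\in P}f_u\Big\|_2^2\le|P|^2+\frac{4n^2}{L^2}+O\big(L^{13}n^{3/2}\big)
\le|P|^2+\frac{5n^2}{L^2}.
\]
If this vector is supported on $Q$, then by the Cauchy--Schwarz inequality the
sum of its entries is at most $|P|\sqrt{|Q|}+3\sigma$. When $H$ is complete,
we take $P=Q=V(H)$. When $H$ is bipartite, we take $P$ and $Q$ to be its
parts, in both orders, and add the two bounds.
\end{proof}

\begin{claim}\label{cl:Pi}
We have $\log M(F)\le\Phi+3\sigma-\eps\Psi$ and $|\Pi|\le\Phi+3\sigma$.
Moreover, $\Pi$ contains at most $n^2/L^2$ four-cycles.
\end{claim}

\begin{proof}
Since $\log\omega(1)=1$, Lemmas~\ref{lem:match} and~\ref{lem:clusters}$(iii)$
give
\[
\log M(F)\le\frac12\sum_u\sum_{X\in\X_u}\sqrt{|X^\circ|}-\eps\Psi.
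\]
Each edge of $\Pi$ accounts for two terms of this sum, both equal to $1$. The
first two assertions thus follow from Claim~\ref{cl:CS}. If $uvu'v'$ is a
four-cycle in $\Pi$, then $\{v\}$ and $\{v'\}$ are distinct cores at $u$, and
$\{u\}$ and $\{u'\}$ are distinct cores at $v$. So the cycle is generic, and
Proposition~\ref{prop:cont}$(iii)$ applies.
\end{proof}

\begin{claim}\label{cl:K}
If $G\in\F(H)$ corresponds to $S$, then there is a set $K\subseteq G$ with
$|K|\le\sigma$ such that $G\setminus(S\cup K)$ is a matching in $F$. Moreover,
$|G\setminus\Pi|\le\Psi+O(\sigma)$.
\end{claim}

\begin{proof}
At most $n(L^{12})^{513}\le\sigma/2$ pairs of distinct vertices are at
distance at most $512$ in $D$. Each such pair is joined by at most one path of
length two in $G$. Let $K$ consist of the edges of these paths. If
$ux,uy\in G$, where $x$ and $y$ are distinct members of one cluster at $u$,
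then $ux,uy\in K$ by Lemma~\ref{lem:clusters}$(i)$. So $G\setminus(S\cup K)$
is a matching in $F$. Each of its edges outside $\Pi$ meets a vertex of $F$ of
degree at least two, and there are at most $\Psi$ such vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:struct}]
There are $2^{O(\sigma\log n)}$ choices for the pair $(S,K)$. By
Claims~\ref{cl:Pi} and~\ref{cl:K}, the number of graphs $G\in\F(H)$ for which
$\Psi>\sigma\log^2n$ is therefore at most
\[
2^{O(\sigma\log n)}\cdot2^{\Phi+3\sigma-\eps\sigma\log^2n}\le2^{\Phi-\sigma}.
\]
Every other $G$ satisfies $|G\setminus\Pi|\le2\sigma\log^2n$. For these graphs
there are $2^{O(\sigma\log^3n)}$ choices for the pair $(S,G\setminus\Pi)$, and
then at most $2^{\Phi+3\sigma}$ choices for $G\cap\Pi$. This proves $(a)$.

For $(b)$, let $\xi=n^{3/2}/L^{1/3}=\sigma L^{2/3}$. If $|\Pi|<\Phi-\xi$, then
there are at most $2^{\Phi-\xi}$ choices for $G\cap\Pi$. Otherwise, since
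$|\Pi|\le n^{3/2}$, Hoeffding's inequality shows that at most
\[
2^{|\Pi|+1}\exp\big(-2\xi^2/n^{3/2}\big)
\le2^{\Phi+3\sigma+1}\exp\big(-2\sigma L^{1/3}\big)
\]
subsets of $\Pi$ have a size that differs from $|\Pi|/2$ by more than $\xi$.
Both savings outweigh the factor $2^{O(\sigma\log^3n)}$. Hence all but at most
$3\cdot2^{\Phi-\sigma}\le2^{\Phi-n^{7/5}}$ graphs $G\in\F(H)$ satisfy
\[
\big||\Pi|-\Phi\big|\le\xi,\qquad|G\setminus\Pi|\le2\sigma\log^2n
\qquad\text{and}\qquad\big||G|-\Phi/2\big|\le2\xi.
\]
As $2\xi\le n^{3/2-c}$ and $n^2/L^2\le n^{2-c}$, the theorem follows.
\end{proof}

\section{Finite lattices}\label{sec:lattice}

In this section we deduce Theorems~\ref{thm:count} and~\ref{thm:typical} from
Theorem~\ref{thm:struct}. If $x\lessdot y$, then we call $y$ an \emph{upper
cover} of $x$, and $x$ a \emph{lower cover} of $y$. The only property of
lattices that we need is the following:
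\begin{equation}\label{eq:join}
\text{if }x\lessdot z,\ x'\le z\text{ and }x'\not\le x,
\text{ then }z=x\vee x'.
\end{equation}
It holds because $x<x\vee x'\le z$. In particular, two distinct elements have
at most one common upper cover.

\subsection{Hasse diagrams are nearly bipartite}

A lattice can have many levels, and it is not obvious that they cannot all
contribute to $\ell(n)$. The next proposition shows that only two levels
matter.

\begin{prop}\label{prop:lattice}
The elements of any lattice of size $n$ can be partitioned into sets $P$ and
$Q$ so that all but $O(n^{4/3})$ covering pairs $x\lessdot y$ have $x\in P$
and $y\in Q$.
\end{prop}

\begin{proof}
Let $k=\lceil n^{1/3}\rceil$. Let $P$ be the set of elements with at least
$2k$ upper covers, and let $Q$ be its complement. Call an element \emph{rich}
if more than $k$ of its upper covers lie in $P$. For a covering pair
$x\lessdot y$, define
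\[
U(x,y)=\{z: z\ge x\text{ and }z\not\ge y\}.
\]

\begin{claim}\label{cl:rich}
If $x$ is rich and $x\lessdot y$, then $|U(x,y)|\ge k^2$.
\end{claim}

\begin{proof}
Choose distinct upper covers $y_1,\dots,y_k\in P$ of $x$, all different from
$y$. Then $y\not\le y_i$, so by~\eqref{eq:join} at most one upper cover of
$y_i$ lies above or equals $y$. At most $k-1$ upper covers of $y_i$ are also
upper covers of some $y_j$ with $j\ne i$. This leaves at least $k$ upper
covers of $y_i$ that belong to $U(x,y)$ and cover no other $y_j$.
\end{proof}

If $x$ and $x'$ are distinct lower covers of $y$, then $x\vee x'=y$
by~\eqref{eq:join}, so $U(x,y)$ and $U(x',y)$ are disjoint. By
Claim~\ref{cl:rich}, each element therefore has at most $n/k^2$ rich lower
covers.

It follows that at most $n^2/k^2$ covering pairs $x\lessdot y$ have $x$ rich.
Of the others, at most $kn$ have $y\in P$ and at most $2kn$ have $x\in Q$. The
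total is $O(n^{4/3})$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:count} and~\ref{thm:typical}}

Given a lattice on $\{1,\dots,n\}$, take $P$ and $Q$ as in
Proposition~\ref{prop:lattice}, and put $a=|P|$ and $b=|Q|$. Let $H$ be the
complete bipartite graph with parts $P$ and $Q$. Let $G\subseteq H$ consist of
the covering pairs $x\lessdot y$ with $x\in P$ and $y\in Q$, and let $R$ be
the set of all other covering pairs.

Two elements of $P$ have at most one common upper cover, so $G\in\F(H)$. The
lattice is determined by $(P,R,G)$, and there are $2^{O(n^{4/3}\log n)}$
choices for $(P,R)$. Finally,
\begin{equation}\label{eq:Phi}
\Phi(H)=\frac{\sqrt{ab}\,\big(\sqrt a+\sqrt b\big)}2\le\sqrt{abn/2}\le m.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The upper bound follows from~\eqref{eq:Phi} and Theorem~\ref{thm:struct}$(a)$.

For the lower bound, we recall the construction from projective planes. Let
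$q$ satisfy~\eqref{eq:prime} with $N=(n-2)/2$. Choose any set of incidences in
a projective plane of order $q$, and put a point below a line when their
incidence has been chosen. Add enough isolated elements to bring the total to
$n-2$, and then add a least and a greatest element. Two points lie below at
most one common line, and two lines lie above at most one common point, so the
result is a lattice. The plane has more than $q^3$ incidences, and hence
\begin{equation}\label{eq:lower}
\log\ell(n)\ge q^3\ge m-O(n^{4/3}).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typical}]
Call a lattice \emph{exceptional} if $\Phi(H)<m-2n^{3/2-c}$, or if $G$ is one
of the exceptions in Theorem~\ref{thm:struct}$(b)$. By
Theorem~\ref{thm:struct} and~\eqref{eq:Phi}, at most
$2^{m-n^{7/5}+O(n^{4/3}\log n)}$ lattices are exceptional.
By~\eqref{eq:lower}, this is $o(\ell(n)/n!)$, so they are negligible both
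among labelled lattices and among isomorphism classes.

Consider any other lattice, and let $\Pi$ be given by
Theorem~\ref{thm:struct}$(b)$. The lattice has $|G|+|R|=(1/2+o(1))m$ covering
pairs, and all but $o(m)$ of them belong to $G\cap\Pi$. We also have
$|\Pi|=(1+o(1))m$, and~\eqref{eq:Phi} forces $a,b=(1/2+o(1))n$.

It remains to check the codegrees in $\Pi$. For distinct $x,x'\in P$, let
$t(x,x')$ be the number of their common neighbours in $\Pi$. By convexity,
\[
\sum_{\{x,x'\}}t(x,x')=\sum_{y\in Q}\binom{d_\Pi(y)}2
\ge b\binom{|\Pi|/b}2=(1+o(1))\binom a2.
\]
On the other hand, $\sum\binom{t(x,x')}2$ is the number of four-cycles in
$\Pi$, which is $o(n^2)$. The quantity $t-2\binom t2$ equals $1$ when $t=1$,
and is at most $0$ for every other integer $t\ge0$. Hence $t(x,x')=1$ for all
but $o(n^2)$ pairs in $P$. The same argument applies to $Q$, so $\Pi$ is a
$\delta$-plane when $n$ is large.
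\end{proof}

\end{document}
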